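# The Yau–Tian–Donaldson correspondence for generalized Kähler surfaces of symplectic type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,J)$ be a compact Kähler surface, $\pi_J\neq0$ a holomorphic Poisson tensor with nonempty zero divisor $D$, and $\alpha$ a Kähler class. We prove that $\alpha$ contains a symplectic type generalized Kähler structure of constant scalar curvature with Poisson tensor $\pi_J$ if and only if the K-energy is coercive, modulo Poisson automorphisms, on the Kähler metrics in which $\pi_J$ has norm at most one. In particular, existence does not depend on the size of $\pi_J$. When $\alpha$ is rational and the reduced Poisson automorphism group is trivial, existence is equivalent to uniform K-stability tested on the valuations with $A(v)\le v(D)$. The divisor $D$ may be singular or nonreduced, and $\alpha$ need not contain a Kähler metric of constant scalar curvature.

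## 1. Introduction

Calabi asked which Kähler classes contain a metric of constant scalar curvature (cscK). The analytic answer is coercivity of the K-energy [CC, BDL2]. The algebraic answer is a uniform version of the Yau–Tian–Donaldson (YTD) correspondence [Li, BJ3, DZ]. Apostolov, Streets and Ustinovskiy [ASU] posed the same problem for generalized Kähler (GK) structures on a holomorphic Poisson manifold. In this paper we give both kinds of answer in complex dimension two.

### 1.1. Generalized Kähler structures of constant scalar curvature

A GK structure of symplectic type on $(M,J)$ is a symplectic form $F$ taming $J$ for which $I=-F^{-1}J^*F$ is integrable. Write $-FJ=g+b$ with $g$ symmetric and $b$ skew. Then $\pi=\frac12[I,J]g^{-1}$ is the real part of a holomorphic Poisson tensor $\pi_J$. Let $\mathcal{GK}_{\pi,\alpha}$ be the space of such structures with given $\pi_J$ and $[F]=\alpha$. The momentum map of Boulanger [Bo] and Goto [Go1] was identified in [ASU] with
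$$\mathrm{Gscal}=\mathrm{Scal}_g-\tfrac1{12}|db|_g^2+2\Delta_g\log\tfrac{dV_g}{dV_F}-\big|d\log\tfrac{dV_g}{dV_F}\big|_g^2 .$$
We call $F$ *cscGK* when this function is constant.

The generalized Kähler Calabi program of [ASU] asks for a stability criterion for existence. Apostolov, Pym and Streets [APS] defined Poisson K-polystability and conjectured that it characterizes existence for all *small* multiples of $\pi_J$. When $\pi_J$ has zeros, the existence results known to us either reduce to the Kähler equation or come from perturbing a Kähler solution [Bo, Go2, ASU, APS, HS]. Whether a large Poisson tensor brings new obstructions was left open even for toric surfaces [ASU, Question 6.18].

Throughout, $(M,J)$ is a compact Kähler surface, $\pi_J\neq0$ has zero divisor $D\ne\emptyset$, and $\alpha$ is a Kähler class. We write $G=\mathrm{Aut}_{\rm red}(J,\pi_J)$ for the connected group of reduced Poisson automorphisms, and $\mathcal{GK}_{t\pi,\alpha}$ for the space attached to $t\pi_J$, $t\in\mathbb C^*$.

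### 1.2. Existence and coercivity

Let $\widehat{\mathbf M}$ be the K-energy and $\widehat{\mathbf J}$ Aubin's functional $I-J$ on the Kähler metrics in $\alpha$.

**Theorem 1.1.** *The following are equivalent.*

- (a) *$\mathcal{GK}_{t\pi,\alpha}$ contains a cscGK structure for some $t\in\mathbb C^*$.*
- (b) *It contains one for every $t\in\mathbb C^*$.*
- (c) *$\widehat{\mathbf M}$ is $G$-invariant, and there are $\delta,C>0$ such that*
$$\widehat{\mathbf M}(\omega)\ge\delta\inf_{\sigma\in G}\widehat{\mathbf J}(\sigma^*\omega)-C$$
*for all Kähler metrics $\omega\in\alpha$ with $|\pi_J|_\omega\le1$.*

### 1.3. Poisson stability

Let $\alpha$ be rational. A *divisorial measure* is a probability measure $m=\sum m_i\delta_{v_i}$ on finitely many valuations $v_i=c_i\,\mathrm{ord}_{E_i}$, with $c_i\in\mathbb Q_{\ge0}$ and $E_i$ a prime divisor over $M$. Following [BJ2], put
$$\|m\|_\alpha=\sup_{\xi}\Big\{\min_i\xi_i+\frac1{\alpha^2}\int_{\min\xi_i}^\infty\mathrm{vol}(\alpha;\,v_i\ge\lambda-\xi_i\ \forall i)\,d\lambda-\sum m_i\xi_i\Big\},$$
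$$\beta(m)=\int A\,dm+\frac{d}{ds}\Big|_{s=0}\|m\|_{\alpha+sK_M},$$
where $A$ is the log discrepancy. We call a valuation *admissible* if $A(v)\le v(D)$, and a measure admissible if it is carried by such valuations. The triple $(M,\pi_J,\alpha)$ is *uniformly Poisson stable* if, for some $\delta>0$, we have $\beta(m)\ge\delta\|m\|_\alpha$ for all admissible divisorial measures.

This is a uniform version of the notion of [APS]. On a normal test configuration, $\pi_J$ has order $b_E(v_E(D)-A(v_E))$ along a component $E$ of the central fibre of multiplicity $b_E$. So $\pi_J$ extends exactly when the associated Monge–Ampère measure is admissible.

**Theorem 1.2.** *Let $\alpha$ be rational. Then $(M,\pi_J,\alpha)$ is uniformly Poisson stable if and only if $G$ is trivial and $\mathcal{GK}_{t\pi,\alpha}$ contains a cscGK structure for one, equivalently every, $t\in\mathbb C^*$.*

**Corollary 1.3.**

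- (a) *If $D$ is smooth and connected, then cscGK structures exist in every rational Kähler class, for every $t$. This includes the blow-up of $\mathbb P^2$ at any number of points of a smooth cubic.*
- (b) *If $\alpha$ contains a cscK metric and $\mathrm{Aut}_{\rm red}(M)$ is trivial, then cscGK structures exist for every Poisson tensor. The cscGK structures of [ASU, APS] on surfaces exist for all $t$, not only small $t$.*
- (c) *If $M$ is del Pezzo, $\alpha=c_1(M)$ and $G$ is trivial, then a cscGK structure exists if and only if $\inf A(E)/S(E)>1$ over the admissible divisors $E$. Here $S$ is the expected order of vanishing.*

### 1.4. The method

We parametrize $\mathcal{GK}_{\pi,\alpha}$ by volume forms. The proof then has three parts.

First, the Mabuchi functional of [ASU] equals the K-energy plus a barrier term, up to an error small compared with the entropy (Theorem 4.2). Second, an entropy bound gives all higher estimates (Theorem 5.1). Both parts use an estimate for $\bar\partial$ along the ruling of $M$ (Proposition 3.5). Third, a continuity path twisted by a *taming* form replaces the missing theory of GK geodesics (Proposition 6.1).

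The outline of the a priori estimates is that of Chen–Cheng [CC], and the passage to valuations follows [BBJ, Li]. Other borrowed ideas are credited where they are used.

We do not treat higher dimensions or nonconstant extremal structures. Nor do we claim that the non-uniform stability of [APS] implies ours.

## 2. Generalized Kähler structures of symplectic type on surfaces

### 2.1. Conventions

We use the conventions of [ASU], with $d^c=d^c_J$ and $dd^c=2\sqrt{-1}\partial\bar\partial$. Since $D\ne\emptyset$, no positive multiple of $K_M$ has a section. Hence $M$ is projective and birationally ruled, with $h^{2,0}=0$. Rescaling $F$ and $\pi_J$ inversely, we assume $\alpha^2=1$.

On $M\setminus D$ put
$$\Omega=-\pi^{-1}J-\sqrt{-1}\,\pi^{-1},\qquad\Lambda=2\,\Omega\wedge\bar\Omega .$$
The form $\Omega$ is a constant multiple of $\pi_J^{-1}$, and $\Lambda$ has infinite mass. By Yau's theorem there is a Kähler form $\omega_0\in\alpha$ with $\mu_0:=\omega_0^2=q_0\Lambda$ and $q_0\le\frac18$. Put $\rho_0=-dd^c\log\mu_0$. Then $\rho_0+dd^c\log q_0$ is a positive multiple of $[D]$.

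For a volume form $\mu$ of mass one, let $\hat\omega_\mu\in\alpha$ be the Kähler form with square $\mu$. The entropy $\mathbf H(\mu)=\int\log(\mu/\mu_0)\,\mu$ satisfies
$$\int u\,\mu\le\mathbf H(\mu)+\log\int e^u\mu_0. \tag{2.1}$$

A *taming form* is a closed real $2$-form $F$ with $\omega:=F^{1,1}>0$. We put
$$Lu=dd^cu\wedge F=dd^cu\wedge\omega,\qquad\|du\|_\omega^2=\int du\wedge d^cu\wedge\omega .$$
Since $dd^c\omega=0$, the image of $L$ consists of the $4$-forms of integral zero. Stokes' theorem gives
$$\int\zeta(u)\,Lu=-\int\zeta'(u)\,du\wedge d^cu\wedge\omega. \tag{2.2}$$
We often use $\omega\wedge\omega'\ge\sqrt{\omega^2\,\omega'^2}$ for positive $(1,1)$-forms.

### 2.2. Volume forms as coordinates

For a $(2,0)$-form $B$ put $\|B\|^2=2\int B\wedge\bar B$. Since $h^{2,0}=0$, the form $B+\bar B$ is the $\omega_0$-self-dual part of a unique exact form. Let $\Xi=\Xi(B)$ be the anti-self-dual part of that form. It is a primitive $(1,1)$-form with $\int\Xi^2=-\|B\|^2$, and $B\mapsto\Xi(B)$ is a pseudodifferential operator of order zero.

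**Lemma 2.1.** *Let $\alpha'$ be a Kähler class and $\nu$ a volume form of mass $\alpha'^2-\|B\|^2>0$. Then $\alpha'$ contains a unique taming form with $F^{2,0}=B$ and $\omega^2=\nu$.*

*Proof.* Let $\omega_0'\in\alpha'$ be Kähler. By the $dd^c$-lemma we must have $\omega=\omega_0'+\Xi+dd^c\varphi$. The form $\omega_0'+\Xi$ is $dd^c$-closed, its square has positive integral, and it pairs positively with $\omega_0$ and with every curve. Buchdahl's criterion [Bu] says that such a form becomes positive after adding $dd^c$ of a function.

The Hermitian Monge–Ampère equation $\omega^2=c\nu$ is then solvable for some constant $c$ [TW], and integration gives $c=1$. Uniqueness follows from the maximum principle. ∎

Let $\mathcal V$ be the convex set of smooth positive volume forms $\mu=q\Lambda$ of mass one with $q<1$. For $0<c\le\frac12$, let $\mathcal V_c$ be the convex subset on which $\int(1-q)\mu\ge c$.

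**Proposition 2.2.** *The map $F\mapsto\mu=F^2$ is a diffeomorphism $\mathcal{GK}_{\pi,\alpha}\to\mathcal V$, and*
$$B=F^{2,0}=-q\Omega,\qquad\omega^2=(1-q)\mu. \tag{2.3}$$

*Proof.* By [ASU, §2.7], a taming form in $\alpha$ lies in $\mathcal{GK}_{\pi,\alpha}$ if and only if $FJ+J^*F=F\pi F$, and then $I=J-\pi F$. Off $D$ this condition says that $(J-\pi F)^2=-1$. Equivalently $(\Omega+F)^2=0$, and then $\Omega+F$ has type $(2,0)$ for $I$.

The equation $F^2=-2F\wedge\Omega$ is the same as $B=-q\Omega$, and it gives $\omega^2=(1-q)\mu$. Note that $q\Omega=\mu/2\bar\Omega$ is smooth across $D$. Lemma 2.1 gives bijectivity. The implicit function theorem gives smoothness, also in Hölder spaces. ∎

### 2.3. The scalar curvature and the Mabuchi functional

Put $y=\mu/\mu_0$ and $\mathsf k(q)=-\log(1-q)+\frac q{1-q}$, and define
$$\Psi=\log q+\mathsf k(q),\qquad f=\Psi-\log q_0=\log y+\mathsf k(q).$$
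The function $f$ is smooth on $M$. On $\{\Psi\ge1\}=\{q\ge\frac12\}$ we have $\frac1{q(1-q)}\le4\Psi$.

By (2.3), $\det(I+J)$ and $\det(I-J)$ are constant multiples of $(1-q)^2$ and $q^2$. Off $D$, the identity [ASU, (3.5)], taken from [AFSU], therefore reads
$$\mathrm{Scal}_g-\tfrac1{12}|db|_g^2=-\Delta_g\log\big(q(1-q)\big)+\langle d\log q,\,d\log(1-q)\rangle .$$
Hence $\mathrm{Gscal}=-(1-q)\Delta_g\Psi$. Since $d\omega=dq\wedge(\Omega+\bar\Omega)$, we have $d^c\Psi\wedge d\omega=0$, so $L\Psi=\frac12\Delta_g\Psi\;\omega^2$. Thus
$$\tfrac12\,\mathrm{Gscal}\cdot\mu=(\rho_0-dd^cf)\wedge F. \tag{2.4}$$

Tangent vectors to $\mathcal{GK}_{\pi,\alpha}$ have the form $\dot F=dd^c_I\phi$ with $\int\phi\,\mu=0$. They satisfy $\int u\,\dot\mu=2\int\phi\,Lu$ [ASU, Lemma 2.6, Proposition 2.17]. For a closed $2$-form $\chi$, define $u_\chi$ up to a constant by
$$(\chi+dd^cu_\chi)\wedge F=c_\chi\mu,\qquad c_\chi=[\chi]\cdot\alpha,$$
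and define a $1$-form on $\mathcal V$ by
$$\vartheta_\chi(\phi)=2\int\phi\,\chi\wedge F=-\int u_\chi\,\dot\mu .$$

**Lemma 2.3.** *If $\chi$ has type $(1,1)$, then $\vartheta_\chi$ is closed.*

*Proof.* Put $\chi'=2c_\chi F-\chi-dd^cu_\chi$. Then $\chi'\wedge(\Omega+F)=0$, so $\chi'$ has type $(1,1)$ for $I$. Differentiating the equation for $u_\chi$ in the direction $\phi_2$ gives $L\dot u_\chi=\chi'\wedge dd^c_I\phi_2$. Therefore
$$-\int\dot u_\chi\,\dot\mu_1=2\int d\phi_1\wedge d_I^c\phi_2\wedge\chi',$$
which is symmetric in $\phi_1,\phi_2$. ∎

Let $\mathbf J_\chi$ be the primitive of $\vartheta_\chi$ vanishing at $\mu_0$. Put $\mathbf J=\mathbf J_{\omega_0}$ and
$$\mathbf M(\mu)=\mathbf H(\mu)-\int\log(1-q)\,\mu-\mathbf J_{\rho_0}(\mu).$$
By (2.4), $d\mathbf M(\phi)=-\int\phi\,\mathrm{Gscal}\,\mu$. So $\mathbf M$ is twice the Mabuchi functional of [ASU], and its critical points are the cscGK structures.

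A hat denotes the same object built from $\hat\omega_\mu$ in place of $F$. Thus $\widehat{\mathbf J}\ge0$ is Aubin's functional, and $\widehat{\mathbf M}=\mathbf H-\widehat{\mathbf J}_{\rho_0}$ is the K-energy. We recall that $|\widehat{\mathbf J}_\chi|\le C(1+\widehat{\mathbf J})$ and $\widehat{\mathbf J}\le C(1+\mathbf H)$. For $\chi=\omega_0+dd^c\psi$ we have
$$\mathbf J_\chi-\mathbf J=\widehat{\mathbf J}_\chi-\widehat{\mathbf J}=\int\psi\,(\mu-\mu_0). \tag{2.5}$$

**Lemma 2.4.** *Let a Hamiltonian deformation satisfy the geodesic equation $\dot\phi=\mathrm{tr}_F(d\phi\wedge Jd\phi)$ at time zero, and put $Y=F^{-1}d\phi$. At time zero, the derivative of $d\mathbf M(\phi)$ is a positive multiple of $\|\mathcal L_YJ\|^2$. The derivative of $\vartheta_\chi(\phi)$ is $\int\chi(Y,JY)\,\mu$.*

*Proof.* The first claim is [ASU, Proposition 5.7], whose proof uses the equation at one time only. The second derivative equals
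$$2\int\big(\dot\phi\,\chi\wedge F-d\phi\wedge Id\phi\wedge\chi\big).$$
Here $\dot\phi=\mathrm{tr}_F(d\phi\wedge Id\phi)$ and $F^{-1}Id\phi=JY$. It remains to apply the identity
$$\mathrm{tr}_F(a\wedge a')\,\chi\wedge F-a\wedge a'\wedge\chi=\tfrac12\chi(F^{-1}a,F^{-1}a')\,F^2,$$
which is checked in a Darboux basis. ∎

## 3. Potential theory for taming forms

### 3.1. Bounds for potentials

**Lemma 3.1.** *Suppose $\|B\|\le1$, $2\omega_0+\Xi(B)+dd^c\theta>0$ and $\sup\theta=0$. Then $\theta$ is uniformly bounded in $L^1$ and in BMO. In particular $\int e^{-a\theta}\mu_0\le C$ for uniform $a,C>0$.*

*Proof.* By Lemma 2.1 there is $\theta'$ with $2\omega_0-\Xi+dd^c\theta'>0$. Since $\Xi$ is primitive, both $\Delta_0\theta$ and $\Delta_0\theta'$ are at least $-C$. This gives the $L^1$ bound.

The function $\theta+\theta'$ is $4\omega_0$-plurisubharmonic. Lelong's monotonicity formula therefore gives $\int_{\mathbb B_r}|\Delta_0\theta|\le Cr^2$ on all balls. Green's formula then gives $\int_{\mathbb B_r}|d\theta|\le Cr^3$. The Poincaré and John–Nirenberg inequalities finish the proof. ∎

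**Lemma 3.2.** *If $\|B\|\le\epsilon$ and $\|B\|_{H^{1/4}}\le\epsilon R$ with $R\ge2$, there is a smooth $\theta$ with*
$$C\epsilon\,\omega_0+\Xi(B)+dd^c\theta>0,\qquad|\theta|\le C\epsilon\log R .$$

*Proof.* By scaling, let $\epsilon=1$. Suppose first that $\|\Xi\|_{C^1}\le R$. Take $\theta$ as in Lemma 3.1 and mollify it at scale $c/R$ in each chart of a fixed cover. The mollifications $\theta_j$ satisfy $dd^c\theta_j\ge-C\omega_0-\Xi$. By the BMO bound, $|\theta_j|\le C\log R$, and $|\theta_j-\theta_k|\le C$ on overlaps. Add fixed cutoff functions and take a regularized maximum, as in [BK]. This glues the $\theta_j$ at the cost of $C\omega_0$.

In general, decompose $B=\sum_{k\ge0}B_k$ spectrally for the Laplacian, cutting at the frequencies $(2^kR)^4$. Then $\|B_k\|\le C2^{-k}$ and $\|\Xi(B_k)\|_{C^1}\le(2^kR)^C$. Apply the first case to each piece and sum. A sufficiently remote tail is small in $C^0$ and needs no potential. ∎

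The next proof uses the subsolution device of Guedj–Lu [GL].

**Lemma 3.3.** *Let $\nu\le e^N\mu_0$ be a volume form, $N\ge1$, and let $U$ be compact with $\nu(U)\le\epsilon^2<\frac14$. There is a Kähler form $\Theta=2\epsilon\omega_0+dd^c\psi$ with $\Theta^2>\nu$ on $U$ and $\mathrm{osc}\,\psi\le C\epsilon(N+|\log\epsilon|)$.*

*Proof.* Solve $\Theta^2=\zeta\nu+c\mu_0$, where $\zeta$ is a cutoff equal to $1$ on $U$ and $0<c\le4\epsilon^2$. After scaling, it suffices to show that $\omega_\psi^2\le e^N\mu_0$ implies $\mathrm{osc}\,\psi\le CN$, where $\omega_\psi=\omega_0+dd^c\psi$.

Normalize $\sup\psi=0$. For large $C$, exponential integrability shows that the density of $\omega_\psi^2$ has small $L^2$ norm on $U'=\{\psi\le-CN\}$. Kołodziej's $L^\infty$ estimate [Ko] gives a uniformly bounded potential $\psi'$ with $\omega_{\psi'}^2>\omega_\psi^2$ on $U'$. The minimum of $\psi-\psi'$ lies outside $U'$, which proves the claim. ∎

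### 3.2. Linear estimates

Write $\|h\|_\mu=\inf_{c\in\mathbb R}\int|h-c|\,\mu$. The next lemma holds equally in any other fixed Kähler class, and it includes the case of Kähler $F$.

**Lemma 3.4.** *Let $F\in\alpha$ be taming, with $\mu=F^2$, $\int\omega^2\ge c$ and $1+\mathbf H(\mu)\le\tau$. Write $\hat\omega_\mu=\omega_0+dd^c\hat\varphi$ with $\sup\hat\varphi=0$, and put $\delta=c/20$.*

*(i) Suppose $|Lu|\le k(\omega_0+\hat\omega_\mu)\wedge\omega$. After adding a constant to $u$,*
$$\pm u\le k\,(C\tau-\hat\varphi-2\Gamma_\pm). \tag{3.1}$$
*Here $F-\delta\omega_0+\delta\,dd^c\Gamma_\pm$ are taming forms whose squares lie between $\mu/2$ and $\mu$. Moreover $\int(|\Gamma_\pm|+|u|/k)\,\nu\le C\tau$ for every probability measure $\nu$ with $\mathbf H(\nu)\le\tau$.*

*(ii) If $\omega^2\ge c\mu$ pointwise, then $\|h\|_\mu\le C\sqrt\tau\,\|dh\|_\omega$ for all Lipschitz $h$.*

*Proof.* (i) Write $\omega=\omega_0+\Xi+dd^c\varphi$ with $\sup\varphi=0$, and normalize $u$ to have median zero for $\omega^2$. By Lemma 3.1 and (2.1), the open set $S=\{u<k,\ \varphi>-C\tau\}$ has $\omega^2(S)\ge c/4$ for large $C$.

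By Lemma 2.1 we can solve
$$\omega'=(1-\delta)\omega_0+\Xi+dd^c\theta>0,\qquad\omega'^2=\zeta\,\omega^2,\qquad\sup\theta=0,$$
where $\frac12\le\zeta\le1$ and $\zeta=1$ off $S$. Put $\Gamma_+=(\theta-\varphi)/\delta$. Off $S$,
$$\delta L\Gamma_+=(\omega'-\omega+\delta\omega_0)\wedge\omega\ge\delta\,\omega_0\wedge\omega .$$
So $L(u+k\hat\varphi+2k\Gamma_+)\ge0$ off $S$, and the maximum principle gives (3.1) for $+u$. The case of $-u$ is the same. The integral bounds follow from Lemma 3.1 and (2.1).

(ii) Let $|g|\le1$ with $\int g\mu=0$, and solve $Lu=g\mu$. Since $\mu\le C\hat\omega_\mu\wedge\omega$, part (i) and (2.2) give $\|du\|_\omega^2\le C\tau$. Also $|B|_\omega\le C$, so
$$\int hg\,\mu=-\int dh\wedge d^cu\wedge F\le C\|dh\|_\omega\|du\|_\omega .$$
Take the supremum over $g$. ∎

### 3.3. Solving $\bar\partial$ along a ruling

**Proposition 3.5.** *There are a curve $Z\supset D$ and a constant $C$ with the following property. Let $\nu=q_1\Lambda$ be smooth on $M$, with $0\le q_1\le1$ and mass $0<n\le1$. Then there are an $L^2$ form $a$ of type $(0,1)$ and a positive current $\gamma=\omega_0+dd^c\psi$ such that*
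$$\bar\partial a=q_1\bar\Omega\ \text{ on }M,\qquad\sqrt{-1}\,\bar a\wedge a\le Cn\,\gamma\ \text{ off }Z .$$
*The function $\psi$ is smooth off $Z$, tends to $-\infty$ along $Z$, and has $\sup\psi=0$.*

*Proof.* If $M=\mathbb P^2$, blow up a point of $D$. Now contract to a $\mathbb P^1$-bundle. There $\Omega=dz\wedge dw/Q$, with $Q$ quadratic in the fibre coordinate $z$ and locally holomorphic in $w$.

If the discriminant of $Q$ vanishes identically, a birational change of $z$ gives $\Omega=dz\wedge\theta_2$, with $\theta_2$ a meromorphic form on the base $\Sigma$. Otherwise let $\Sigma$ be the normalized cover of the base on which the roots of $Q$ are rational, and move the roots to $0$ and $\infty$. Then $\Omega=\frac{dz}z\wedge\theta_2$, where $\theta_2=dw/\sqrt{\mathrm{disc}\,Q}$ has no zeros on $\Sigma$. In this case the complement of the poles of $\theta_2$, with the metric $|\theta_2|^2$, is a flat plane, cylinder or torus.

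In both cases there is a smooth surface $M'$, with a birational morphism to $\mathbb P^1\times\Sigma$ and a generically finite morphism $p:M'\to M$, such that $p^*\Omega=\theta_1\wedge\theta_2$. Here $\theta_1$ is $dz$ or $dz/z$.

Let $0\le k\le1$ have integral $m$ on a flat plane, cylinder or torus. Convolution with the Cauchy kernel solves $\partial_{\bar z}g=k$, with $k$ replaced by $k-\mathrm{mean}(k)$ on the torus. The solution satisfies $|g|\le C\sqrt m$ on the plane and the torus, and $|g|\le C(\sqrt m+m)$ on the cylinder. Being bounded, it solves the equation across the punctures.

Let $m(w)=\int q_1|\theta_1|^2$ be the mass on the fibre over $w$. If $\theta_1=dz$, we solve along these fibres. This gives $a=g\,\bar\theta_2$ with $|g|^2\le Cm(w)$.

If $\theta_1=dz/z$, do the same over the set $\{m(w)\le1\}$. Its complement has $|\theta_2|^2$-area at most $Cn$. So the remaining part of $q_1$ has mass $m'(z)\le C$ on each curve $\{z\}\times\Sigma$. Solving along these curves gives a term $g'\bar\theta_1$ with $|g'|^2\le Cm'(z)$. On a torus the fibrewise means are left over. They form a function of $z$ alone, of integral at most $Cn$, and solving in $z$ gives a term $g''\bar\theta_2$ with $|g''|^2\le Cn$.

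In all cases $\sqrt{-1}\,\bar a\wedge a$ is bounded by a constant times the sum of three closed positive currents on $M'$. Two are the pull-backs of the push-forwards of $p^*\nu$ to $\Sigma$ and to $\mathbb P^1$. The third is $n$ times the pull-back of a fixed area form on $\Sigma$. Each has mass at most $Cn$ and is smooth off a fixed curve. The equation for $a$ holds on all of $M'$, by Fubini's theorem and Stokes' theorem on the fibres.

Push forward by $p$ and divide by its degree. The inequality persists by Cauchy–Schwarz. Finally add $C\omega_0+dd^c\log|s_Z|^2$ times $n$ to the current, where $s_Z$ defines $Z$, and normalize. ∎

For any pluriclosed metric $\omega$ we have $\int_{M\setminus Z}\gamma\wedge\omega\le\int\omega_0\wedge\omega$. Let $F\in\mathcal{GK}_{\pi,\alpha}$ and let $h$ vanish near $D$. Integrating $\int h\nu=2\int h\,\Omega\wedge\bar\partial a$ by parts gives
$$\Big(\int h\,\nu\Big)^2\le Cn\int_{\{dh\neq0\}\setminus Z}\gamma\wedge\omega\ \cdot\int\frac{dh\wedge d^ch\wedge\omega}{q(1-q)}. \tag{3.2}$$

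## 4. Comparison with the Kähler functionals

**Lemma 4.1.** *Let $\mu=q\Lambda\in\mathcal V$ with $1+\mathbf H(\mu)\le\tau$. Let $F_1,F_2$ be taming forms in fixed Kähler classes, with $F_i^{2,0}=-q\Omega$ and $\mu/2\le F_i^2\le2\mu$. Let $\hat\omega_i\in[F_i]$ be Kähler with $\hat\omega_i^2=F_i^2$. Then*
$$(F_1-\hat\omega_1)-(F_2-\hat\omega_2)=dd^cz,\qquad\|z\|_\mu\le C\sqrt\tau .$$

*Proof.* Put $\gamma_i=\omega_i+\hat\omega_i$. Let $a$ be the solution of $\bar\partial a=-q\bar\Omega$ of least $L^2$ norm for the pluriclosed metric $\gamma_1+\gamma_2$. It is smooth by ellipticity, and its norm is bounded by Proposition 3.5. Put $\xi=a+\bar a$. In complex dimension two, the $L^2$ norm of a $1$-form is monotone in the metric, so $\|\xi\|_{\gamma_i}\le C$.

By the $dd^c$-lemma, $F_i-\hat\omega_i=d(\xi+d^cz_i)$. Therefore
$$0=\int z_i\,(F_i^2-\hat\omega_i^2)=-\int dz_i\wedge(\xi+d^cz_i)\wedge(F_i+\hat\omega_i).$$
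Since $\gamma_i^2\ge F_i^2\ge2B\wedge\bar B$, we have $|B|_{\gamma_i}\le C$. Hence $\|dz_i\|_{\gamma_i}\le C\|\xi\|_{\gamma_i}\le C$. Apply Lemma 3.4(ii) to $\hat\omega_i$ and put $z=z_1-z_2$. ∎

**Theorem 4.2.** *For every closed $(1,1)$-form $\chi$ and all $c,\epsilon>0$, there is $C$ such that*
$$|\mathbf J_\chi-\widehat{\mathbf J}_\chi|\le\epsilon\,\mathbf H+C\quad\text{on }\mathcal V_c .$$

*Proof.* Let $\mu\in\mathcal V_c$, $\tau=1+\mathbf H(\mu)$ and $\mu_r=(1-r)\mu_0+r\mu$. Let $u_r,\hat u_r$ be the functions $u_\chi,\hat u_\chi$ at $\mu_r$. Then
$$\mathbf J_\chi(\mu)-\widehat{\mathbf J}_\chi(\mu)=-\int_0^1dr\int(u_r-\hat u_r)(\mu-\mu_0).$$
We have $1-q_r\ge(1-r)/2$, so Lemma 3.4(i) applies with $k=C(1-r)^{-1/2}$. The inner integral is therefore at most $C\tau(1-r)^{-1/2}$.

Also $|\mu-\mu_0|\le\mu_r/(r(1-r))$. By dominated convergence it suffices to prove the following claim: if $1-q\ge c$ pointwise and $1+\mathbf H(\mu)\le\tau\to\infty$, then $\|u_\chi-\hat u_\chi\|_\mu=o(\tau)$. Write $u=u_\chi$ and $\hat u=\hat u_\chi$.

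*Convergence in measure.* Fix a small $s>0$. Let $F_s\in\alpha+s[\chi]$ have the same $(2,0)$-part as $F$, with $F_s^2=(\alpha+s[\chi])^2\mu$. Write $F_s-F=s(\chi+dd^cu^s)$. Expanding $F_s^2$ gives
$$2L(u^s-u)=s[\chi]^2\mu-s^{-1}(\omega_s-\omega)^2 .$$
Now $(\omega_s-\omega)^2\le\big(\sqrt{\omega_s^2}-\sqrt{\omega^2}\big)^2\le Cs^2\mu$. So $L(u^s-u)\ge-Cs\mu$. Since its integral vanishes, $\int|L(u^s-u)|\le Cs$.

Normalize $u^s-u$ to have $\mu$-median zero, and let $h$ be its truncation at $\pm\tau$. By (2.2), $\|dh\|_\omega^2\le Cs\tau$. By Lemma 3.4(ii), $\int|h|\mu\le C\sqrt s\,\tau$. The same argument applies to the Kähler analogue $\hat u^s-\hat u$.

Lemma 4.1 gives $\|u^s-\hat u^s\|_\mu\le C_s\sqrt\tau$. Let $\tau\to\infty$ and then $s\to0$. We conclude that $(u-\hat u)/\tau$ tends to zero in $\mu$-measure, modulo constants.

*Uniform integrability.* Let $\psi$ be a Kähler potential with $\sup\psi=-1$, and put $\mathcal E=\int\psi^2\omega_\psi^2$. The Moser–Trudinger inequality of [DGL, Theorem 2.1] states that $\int\exp(c\psi^2/\sqrt{\mathcal E})\,\mu_0\le C$. If $\omega_\psi^2\le C\mu$, two applications of (2.1) give first $\mathcal E\le C\tau^2$ and then $\int\psi^2\mu\le C\tau^2$.

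This bounds $\hat\varphi/\tau$ in $L^2(\mu)$. Now apply Lemma 4.1 to $F$ and $F-\delta\omega_0+\delta dd^c\Gamma_\pm$. It shows that $\delta\Gamma_\pm$ is a difference of two such Kähler potentials, plus a constant $O(\tau)$, plus a function of $L^1(\mu)$ norm $O(\sqrt\tau)$.

By (3.1), $|u|/\tau$ is thus dominated by a function bounded in $L^2(\mu)$ plus one tending to zero in $L^1(\mu)$. The same holds for $\hat u$. Together with convergence in measure, this proves the claim. ∎

## 5. A priori estimates

We study the solutions $\mu\in\mathcal V$ of
$$Lf=\eta\wedge\omega+h\mu, \tag{5.1}$$
where $\eta$ is a real $(1,1)$-form and $h$ is a function.

**Theorem 5.1.** *If $\eta,h$ range over bounded subsets of $C^\infty$, then the solutions of (5.1) with bounded entropy form a relatively compact subset of $\mathcal V$ in the $C^\infty$ topology.*

### 5.1. The $C^0$ estimate

The first lemma needs no entropy bound.

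**Lemma 5.2.** *If $\int_{M\setminus D}|L\Psi|\le C_0$, then $\mu(\Psi>K)\le C(\log K)^{-1/2}$ for $K\ge2$. In particular $\mu\in\mathcal V_c$. Both constants depend only on $C_0$.*

*Proof.* Let $\zeta(x)=\log x/\log K$ on $[1,K]$, extended by $0$ and $1$. Put $\kappa(x)=\int_1^xs\,\zeta'(s)^2ds$, so that $0\le\kappa\le1/\log K$. By (3.2) with $\nu=\mu$, and (2.2),
$$\Big(\int\zeta(\Psi)\mu\Big)^2\le C\int\kappa'(\Psi)\,d\Psi\wedge d^c\Psi\wedge\omega=-C\int\kappa(\Psi)L\Psi\le\frac C{\log K}.\qquad∎$$

**Proposition 5.3.** *Under the hypotheses of Theorem 5.1, $|f|\le C$. Moreover there is a uniformly bounded function $\Gamma$ with $L\Gamma\ge\omega_0\wedge\omega-C\omega^2$.*

*Proof.* Suppose that $N=\sup f\to\infty$ along a sequence of solutions. Note that $\mu/(1-q)\le e^f\mu_0$. By Lemma 5.2 and the entropy bound, $\mu(f>K)\to0$ uniformly as $K\to\infty$. Lemma 5.2 also gives $\|B\|\le1-4\delta$ for a fixed $\delta>0$.

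*Step 1: compactness of $B$.* Inverting $f=\log y+\mathsf k(q_0y)$ gives $y=\mathsf y(x,f)$, with $\mathsf y$ smooth on $M\times\mathbb R$. It satisfies $0<\partial_f\mathsf y\le y$ and $|d_x\mathsf y|\le Cy^2$. Pointwise,
$$y\,|df|_{\omega_0}\,\mu_0\le C\big(e^f\,df\wedge d^cf\wedge\omega\big)^{1/2}(\omega_0\wedge\omega)^{1/2}.$$
By (2.2) and (5.1), $\int_{f<K}e^fdf\wedge d^cf\wedge\omega\le Ce^K$.

So $y_K=\mathsf y(x,\min(f,K))$ has norm at most $Ce^{2K}$ in $W^{1,1}\cap L^\infty$, and hence in $H^{1/4}$. Now $B=-y\,q_0\Omega$, and replacing $y$ by $y_K$ changes $B$ by at most $\mu(f>K)^{1/2}$ in $L^2$. Thus the forms $B$ are precompact in $L^2$, and $\|B\|_{H^{1/4}}\le Ce^{2N}$.

*Step 2: a barrier of size $o(N)$.* Fix a small $\epsilon$. Write $B=B'+B''$, where $B'$ is a spectral projection onto a fixed finite-dimensional space and $\|B''\|\le\epsilon$. Apply Lemma 2.1 in the class $(1-3\delta)\alpha$ to the compact family of forms $B'$, and apply Lemma 3.2 to $B''$. Adding the potentials, we get $\theta$ with
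$$(1-2\delta)\omega_0+\Xi(B)+dd^c\theta>0,\qquad|\theta|\le C\epsilon N+C_\epsilon .$$

Write $\omega=\omega_0+\Xi+dd^c\varphi$ with $\sup\varphi=0$. By Lemma 3.1 and (2.1), the set $U=\{\varphi\le-C\epsilon^{-2}\}$ has $\omega^2(U)\le\epsilon^2$. Take $\Theta,\psi$ from Lemma 3.3 for $\nu=\omega^2$. At a minimum of $\varphi-\theta-\psi$ we have $\omega\ge\Theta$, so this point lies outside $U$. Hence $|\varphi|\le C\epsilon N+C_\epsilon$.

Letting $\epsilon\to0$ slowly, we obtain $\Gamma=(\theta-\varphi)/\delta$ with
$$L\Gamma\ge\omega_0\wedge\omega-C\omega^2,\qquad\sup|\Gamma|=o(N).$$

*Step 3: for every $\epsilon>0$, eventually $\mu(\Psi>10\epsilon N)\le4e^{-N}$.* Choose $C_1$ so that $w=\Psi+C_1\Gamma$ satisfies $Lw\ge\omega_0\wedge\omega-C\mu$ off $D$. Put $m(\ell)=\mu(w>\ell N)$, and fix $\ell\ge\epsilon$ and $0<d\le\epsilon<1$.

Let $\nu$ be a smooth cutoff of $\mu$, equal to $\mu$ where $w\ge(\ell+4d)N$ and to zero where $w\le(\ell+3d)N$. Let $n$ be its mass, and take $\gamma,\psi$ from Proposition 3.5. For a fixed large $C_2$ we have $\mu(\psi<-C_2N)\le e^{-N}$.

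The function $w'=w+(d/C_2)\psi$ satisfies
$$Lw'\ge(d/C_2)\,\gamma\wedge\omega-C\mu .$$
The set $U=\{w'>\ell N\}$ is relatively compact in $M\setminus Z$ and has $\mu(U)\le m(\ell)$. Applying (2.2) to increasing approximations of the indicator of $U$ gives
$$\int_U\gamma\wedge\omega\le Cm(\ell)/d .$$

Let $\zeta$ rise linearly from $0$ to $1$ on $[\ell N,(\ell+d)N]$. Again by (2.2), $\|d\zeta(w')\|_\omega^2\le Cm(\ell)/(dN)$. On $U$ we have $1\le\Psi\le N$, so $1/(q(1-q))\le4N$ there. Moreover $\zeta(w')=1$ on the support of $\nu$ wherever $\psi\ge-C_2N$.

Thus (3.2) gives $n-e^{-N}\le C\sqrt n\,m(\ell)/d$, and therefore
$$m(\ell+4d)\le2e^{-N}+Cd^{-2}m(\ell)^2 .$$
By Lemma 5.2, $m(\epsilon)\to0$. Iterate from $\ell=\epsilon$ with $d=2^{-k}\epsilon$. If the terms all stayed above $4e^{-N}$, the quadratic recursion would force them to zero. So $m(9\epsilon)\le4e^{-N}$, which proves the claim.

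*Step 4: the contradiction.* Put $U=\{f\ge N/2\}$. By Step 3, the part of $U$ where $\Psi>10\epsilon N$ contributes $o(1)$ to $\int_U\mu/(1-q)$. On the rest of $U$ we have $1/(1-q)\le2+10\epsilon N$. For small $\epsilon$ this gives $\log y\ge N/4$, so that part has $\mu$-measure at most $C/N$. As $\epsilon$ is arbitrary,
$$\int_U\frac\mu{1-q}\to0 .$$

Choose $C_1,C_3$ with $L(f+C_1\Gamma)\ge\omega_0\wedge\omega-C_3\mu$. Lemma 3.3 gives $\Theta=o(1)\,\omega_0+dd^c\psi$ with $\Theta^2>C_3^2\mu/(1-q)$ on $U$ and $\mathrm{osc}\,\psi=o(N)$. Then $\Theta\wedge\omega>C_3\mu$ on $U$, so $L(f+C_1\Gamma+\psi)>0$ there. The maximum of this function lies outside $U$. Hence $N\le N/2+o(N)$, which is absurd.

So $f\le C$, and Step 2 with a fixed $\epsilon$ now gives a bounded $\Gamma$. At a minimum of $f-C_1\Gamma$ we get $\omega_0\wedge\omega\le C\mu$. This implies $y/(1-q)\ge c$ at that point, so $f\ge-C$. ∎

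### 5.2. Integral bounds for the metric

We now have $1-q\ge c$, and $\omega^2$ is comparable to $\mu_0$. Let $\nabla$ be the Chern connection of $\omega$, with torsion $T$ and second Ricci form $S$, and put $\Delta u=Lu/\omega^2$. Let $\iota$ be the identity map $(T^{1,0}M,\omega)\to(T^{1,0}M,\omega_0)$, and put
$$E=|\iota|^2=\mathrm{tr}_\omega\omega_0\ge c,\qquad P=|\partial f|^2,\qquad\ell=\log(\omega^2/\mu_0).$$

In a unitary frame, the equation $\partial\omega=-\bar\partial B$ reads $T_{12\bar l}=\lambda q_{\bar l}$. Here $\lambda$ is the coefficient of $-\sqrt{-1}\,\Omega$, and $|\lambda|^{-2}=q(1-q)$. The quantities $q,\ell,B$ are smooth functions of $(x,f)$. Hence $|T|+|\partial\ell|\le C(\sqrt P+\sqrt E)$.

The Bianchi identities and the Chern–Lu formula give
$$S_{k\bar l}=\mathrm{Ric}(\omega_0)_{k\bar l}-\ell_{k\bar l}-\nabla_{\bar i}T_{ik\bar l}-\nabla_k\overline{T_{il\bar i}}, \tag{5.2}$$
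$$\Delta E=|\nabla\iota|^2+\langle S,\omega_0\rangle+O(E^2). \tag{5.3}$$

**Lemma 5.4.** *$\int E^p\mu_0\le C_p$ for every $p$.*

*Proof.* Put $Q=|\nabla\iota|^2/E-|\partial E|^2/E^2$. This is $E^{-1}$ times the squared norm of the component of $\nabla\iota$ orthogonal to $\iota$. Hence $|\nabla(\omega_0/E)|^2\le CQ$. By (5.3),
$$\Delta\log E\ge Q+\langle S,\omega_0/E\rangle-CE .$$

Let $U=\log E+K_1e^f+K_2\Gamma$. By (5.2) and integration by parts,
$$\int e^{pU}\langle S,\omega_0/E\rangle\,\omega^2\ge-C\int e^{pU}(\sqrt P+\sqrt E)\big(p|\partial U|+\sqrt Q+\sqrt P+\sqrt E\big)\,\omega^2 .$$
Since $\int Le^{pU}=0$, Young's inequality gives
$$0\ge\int e^{pU}\big(-C_p(P+E)+K_1\Delta e^f+K_2\Delta\Gamma\big)\,\omega^2 .$$
We have $\Delta e^f\ge cP-CE$ and $\Delta\Gamma\ge E/2-C$. Choosing first $K_1$ and then $K_2$ large, we get $\int e^{pU}E\,\omega^2\le C_p\int e^{pU}\omega^2$. As $e^U$ is comparable to $E$, Hölder's inequality finishes the proof. ∎

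### 5.3. The gradient estimate

Chen–Cheng use the weight $\sqrt y$ for $P$. We need an additional factor depending on $q$. Put
$$W_1=e^\xi P,\qquad\xi=\tfrac12\log y+\tfrac32\log(1-q)+\epsilon f^2,$$
and write $f_{i,k}=\nabla_k\nabla_if$ and $|\nabla^2f|^2=\sum(|f_{i,k}|^2+|f_{i\bar k}|^2)$.

**Lemma 5.5.** *For small $\epsilon>0$, wherever $P>0$,*
$$\Delta W_1+C\frac{|\partial W_1|^2}{W_1}\ge c\,(|\nabla^2f|^2+P^2)-C(|\nabla\iota|^2+E^2).$$

*Proof.* The Bochner formula is
$$\Delta P=|\nabla^2f|^2+2\,\mathrm{Re}\big((\Delta f)_if_{\bar i}+T_{ik\bar p}f_{p\bar k}f_{\bar i}\big)+S_{i\bar l}f_lf_{\bar i}.$$
By (5.1), $|\Delta f|\le CE$ and $|\partial\Delta f|\le C(|\nabla\iota|\sqrt E+E^{3/2}+\sqrt P)$.

Consider the terms which contain $\Delta f$, $\mathrm{Ric}(\omega_0)$, or an $x$-derivative of one of the functions $q,\ell,B,\xi$ of $(x,f)$. Their total contribution to the left side is at most
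$$C\,(|\nabla\iota|+E+\sqrt{EP})\,(|\nabla^2f|+P+E).$$
Young's inequality absorbs this, so we discard these terms. Writing a prime for $\partial_f$, we have
$$q'=q(1-q)^2,\qquad\ell'=(1-q)(1-2q),\qquad\xi'=\tfrac12(1-q)(1-4q)+2\epsilon f .$$

What remains is homogeneous, so we may assume $P=1$. Choose a frame with $f_1=1$, $f_2=0$ and $\lambda>0$; points of $D$ follow by continuity. Put
$$r=\lambda q'=\sqrt q\,(1-q)^{3/2},\qquad a=f_{1\bar1}=-f_{2\bar2},\qquad u=f_{1\bar2},\qquad z=f_{1,2}.$$
Then $T_{12\bar1}=r$, $T_{12\bar2}=0$ and $f_{2,1}=z-r$. By (5.2),
$$S_{1\bar1}=-\ell'a-\ell''+r\bar z+r(z-r).$$
Therefore
$$\Delta P=|f_{1,1}|^2+|f_{2,2}|^2+2|z|^2+2a^2+2|u|^2+2r\,\mathrm{Re}\,u-\ell'a-\ell''.$$

The condition $\partial W_1=0$ means $f_{1,1}=-a-\xi'$ and $z=-\bar u$. Under this condition,
$$\Delta\log W_1=|f_{2,2}|^2+3a^2+(2\xi'-\ell')a+4|u|^2+2r\,\mathrm{Re}\,u+\xi''-\ell''.$$
For $\epsilon=0$ we have $2\xi'-\ell'=-2q(1-q)$, $\xi''-\ell''=q'/2$ and $r^2=(1-q)q'$. The minimum of the expression is then
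$$q'\Big(\frac12-\frac q3-\frac{1-q}4\Big)\ge\frac{q'}6 .$$
For $\epsilon>0$ the minimum changes by $2\epsilon+O(\epsilon q+\epsilon^2)$. Since $q\le Cq'$, it is at least $\epsilon$ when $\epsilon$ is small.

So $\Delta W_1$ is a quadratic form in $(\nabla^2f,P)$ which is uniformly positive definite on the subspace $\partial W_1=0$. Adding a large multiple of $|\partial W_1|^2/W_1$ makes it positive definite. ∎

*Proof of Theorem 5.1.* By (5.2) and (5.3),
$$\Delta E\ge\tfrac12|\nabla\iota|^2-CE(|\nabla^2f|+P+E).$$
Put $W=W_1+KE$ with $K$ large. We claim that
$$\Delta W\ge-C|\partial W|^2/W-CEW .$$
Where $W_1\ge C'E$ with $C'$ large, this follows from Lemma 5.5 and
$$\frac{|\partial W_1|^2}{W_1}\le\frac{4|\partial W|^2}W+\frac{2K^2E|\nabla\iota|^2}{W_1}.$$
Elsewhere $P\le CE$, and the crude bound $\Delta W_1\ge c|\nabla^2f|^2-C(P^2+|\nabla\iota|^2+E^2)$ suffices.

Since $\int LW^p=0$, for all large $p$ the function $u=W^{p/2}$ satisfies $\int|\partial u|^2\mu_0\le Cp\int Eu^2\mu_0$. We have $|du|_{\omega_0}^2\le CE|\partial u|^2$. The embedding $W^{1,3/2}\subset L^{12/5}$ and Lemma 5.4 then give
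$$\|u\|_{L^{12/5}}^2\le Cp\,\|u\|_{L^{11/5}}^2 .$$
Moser iteration and interpolation give $\sup W\le C\int W\mu_0$. The last integral is bounded by (2.2).

Thus $\omega$ is uniformly equivalent to $\omega_0$, and $f$ is uniformly Lipschitz. So $\Xi(B)$ is bounded in $C^{1/2}$. The $C^{2,a}$ estimate for the Monge–Ampère equation with Hölder data [TWWY] bounds $\omega$ in a Hölder norm. Schauder estimates, applied alternately to (5.1) and to $\omega^2=(1-q)\mu$, bound all derivatives. ∎

## 6. Existence and coercivity

Call a functional *proper* if $\mathbf H$ is bounded on the intersection of each of its sublevel sets with each $\mathcal V_c$. By Theorem 4.2 there is $s_1\ge1$ such that, on each $\mathcal V_c$,
$$\mathbf M+s\mathbf J\ge\tfrac12\mathbf H-C\quad(s\ge s_1),\qquad|\mathbf J_\chi|\le C(1+\mathbf H). \tag{6.1}$$
By (2.5), the second bound is uniform over all Kähler forms $\chi\in\alpha$.

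The critical points of $\mathbf M+s\mathbf J_\chi$ satisfy $L\Psi=-s\chi\wedge\omega+\mathrm{const}\cdot\mu$ off $D$. By Lemma 5.2, for $0\le s\le1$ they lie in one $\mathcal V_c$, independent of the Kähler form $\chi\in\alpha$.

Since $d\mathbf M$ is $G$-invariant, $\mathbf M(\sigma^*\mu)-\mathbf M(\mu)$ is a real character of $G$. The same holds for $\widehat{\mathbf M}$. These characters agree: apply Theorem 4.2 to $(\sigma^k)^*\mu_0$, whose entropy is $O(k)$.

### 6.1. A descent path

**Proposition 6.1.** *Let $\chi\in\alpha$ be Kähler and $s>0$. Let $\Upsilon$ be a smooth convex nondecreasing function with bounded derivative. If $\mathbf N=\mathbf M+s\mathbf J_\chi+\Upsilon(\mathbf J)$ is proper, then it has exactly one critical point, and this point is a global minimizer.*

*Proof.* Fix any $\mu_*\in\mathcal V$, with corresponding $F_*$ and $f_*$. For large $K$ the closed form
$$\chi_*=\rho_0-dd^cf_*-s\chi-\Upsilon'(\mathbf J(\mu_*))\,\omega_0+KF_*$$
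is taming. Consider the equations
$$d\mathbf N+r\,\vartheta_{\chi_*}=0,\qquad0\le r\le1. \tag{6.2}$$
The form $\mu_*$ solves (6.2) at $r=1$. By (2.3), $\chi_*^{0,2}\wedge B$ is a fixed smooth multiple of $\mu$. So (6.2) has the form (5.1), with bounded data.

Equation (6.2) can be written as $f+u=\mathrm{const}$, where $u$ is of the form $u_{\chi'}$ and has two more derivatives than $\mu$. Its linearization in Hölder spaces is thus a positive multiplication operator plus a compact operator. It has index zero, and its kernel consists of smooth forms.

At a solution, the linearization is a bilinear form $\mathcal B$, and $\mathcal B(\phi,\phi)$ can be computed along any curve with velocity $\phi$. Lemma 2.4 gives $\mathcal B(\phi,\phi)>0$ for $\phi\ne0$. So the linearization is invertible, also at $r=0$.

Along the branch $\mu_r$ through $\mu_*$, with velocity $\phi$, differentiating (6.2) gives $\mathcal B(\phi,\cdot)=-\vartheta_{\chi_*}$. Hence
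$$\frac d{dr}\mathbf N(\mu_r)=-r\,\vartheta_{\chi_*}(\phi)=r\,\mathcal B(\phi,\phi)\ge0 .$$
So $\mathbf N(\mu_r)\le\mathbf N(\mu_*)$. By Lemma 5.2 the branch stays in some $\mathcal V_c$, and properness bounds its entropy. By Theorem 5.1 it extends to $r=0$, where it ends at a critical point of $\mathbf N$.

The endpoint depends continuously on $(\mu_*,K)$, which ranges over a connected set. Critical points are isolated, so the endpoint is constant. It therefore minimizes $\mathbf N$. If $\mu_*$ is itself critical, the branch is constant, which proves uniqueness. ∎

**Corollary 6.2.** *For $s>0$ and $\chi\in\alpha$ Kähler, every critical point of $\mathbf M+s\mathbf J_\chi$ is a global minimizer.*

*Proof.* Given a critical point and any other point, choose $\Upsilon$ vanishing near the values of $\mathbf J$ at both, with slope $s_1$ at $+\infty$. Then $\mathbf N$ is proper by (6.1), and Proposition 6.1 applies. ∎

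### 6.2. Coercivity implies existence

Put $\widehat{\mathbf J}_G(\mu)=\inf_\sigma\widehat{\mathbf J}(\sigma^*\mu)$ and $\mathbf H_G(\mu)=\inf_\sigma\mathbf H(\sigma^*\mu)$. For $K>0$ consider the condition

$(\mathrm C_K)$: $\widehat{\mathbf M}$ is $G$-invariant, and $\widehat{\mathbf M}\ge\delta\,\widehat{\mathbf J}_G-C$ on $\{\mu\le K\Lambda\}$ for some $\delta,C>0$.

**Proposition 6.3.** *If $(\mathrm C_1)$ holds, then $\mathcal{GK}_{\pi,\alpha}$ contains a cscGK structure.*

*Proof.* Choose $\sigma$ nearly realizing $\widehat{\mathbf J}_G(\mu)$. Since $\mathbf H\le\widehat{\mathbf M}+C\widehat{\mathbf J}+C$, we get $\widehat{\mathbf M}(\mu)\ge\delta'\mathbf H(\sigma^*\mu)-C$. By Theorem 4.2, $\mathbf M$ is $G$-invariant and $\mathbf M\ge\frac{\delta'}2\mathbf H_G-C$ on each $\mathcal V_c$.

With (6.1), this shows that $\mathbf M+s\mathbf J$ is proper for $0<s\le1$. Let $\mu_s$ be its minimizer. Comparing the minimizing properties at $s$ and at $1$ gives $\mathbf M(\mu_s)\le\mathbf M(\mu_1)$. So $\mathbf H(\sigma_s^*\mu_s)\le C$ for some $\sigma_s\in G$.

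By minimality and invariance, $\mathbf J(\mu_s)\le\mathbf J(\sigma_s^*\mu_s)\le C$. Then (6.1) bounds $\mathbf H(\mu_s)$. Let $s\to0$ and apply Theorem 5.1. ∎

### 6.3. Existence implies coercivity

**Proposition 6.4.** *If $\mathcal{GK}_{\pi,\alpha}$ contains a cscGK structure, then $(\mathrm C_{1/2})$ holds.*

*Proof.* Let $\mu^\circ$ be cscGK, with $G$-orbit $\mathcal O$. The orbit consists of critical points, so $\mathbf M$ is constant on it. Hence $\mathbf M$ and $\widehat{\mathbf M}$ are $G$-invariant. Let $\chi\in\alpha$ be Kähler.

*Step 1: bifurcation.* This step follows Bando–Mabuchi [BM]. A minimizing sequence for $\mathbf J_\chi$ on $\mathcal O$ has bounded entropy by (6.1), so it subconverges by Theorem 5.1. The corresponding automorphisms are uniformly bi-Lipschitz and subconverge in $G$. Thus the minimum is attained.

By Lemma 2.4, the kernel of the Hessian of $\mathbf M$ at a point of $\mathcal O$ consists of the $\phi$ with $\mathcal L_YJ=0$. Each such $\phi$ generates a geodesic inside $\mathcal O$ [ASU, Proposition 5.5], and $\mathbf J_\chi$ has positive second derivative along it. So $\mathcal O$ is a nondegenerate critical manifold, and the minimum of $\mathbf J_\chi|_{\mathcal O}$ is nondegenerate.

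Lyapunov–Schmidt reduction gives critical points $\mu_s$ of $\mathbf M+s\mathbf J_\chi$ for small $s>0$, tending to this minimum as $s\to0$. They are global minimizers by Corollary 6.2. Letting $s\to0$ gives $\mathbf M\ge\mathbf M(\mu^\circ)$. Similarly,
$$\mathbf M(\mu_j)\to\mathbf M(\mu^\circ)\quad\Longrightarrow\quad\liminf\mathbf J_\chi(\mu_j)\ge\min_{\mathcal O}\mathbf J_\chi. \tag{6.3}$$
Now $\mathbf M+s\mathbf J_\chi$ is proper for all $0<s\le1$. By Proposition 6.1 its minimizers $\mu_s$ form a continuous path, in a set $\mathcal V_c$ independent of $\chi$. We fix this $c$.

*Step 2: an inequality.* Put $\mathbf I_\chi(\mu)=\widehat{\mathbf J}_\chi(\mu)-\widehat{\mathbf J}_\chi(\chi^2)$. This is Aubin's functional of $\hat\omega_\mu$ relative to $\chi$. It is invariant when $G$ acts on both arguments, and it satisfies a quasi-triangle inequality [BBEGZ].

Let $\mu\in\mathcal V_c$ with $\mathbf I_\chi(\mu)\le1$. Then $\mathbf I_\chi(\mu^\circ)\ge\kappa\widehat{\mathbf J}(\mu)-C$ for a fixed $\kappa>0$. By (2.5) and Theorem 4.2,
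$$\mathbf J_\chi(\mu^\circ)-\mathbf J_\chi(\mu)\ge\kappa\,\widehat{\mathbf J}(\mu)-\epsilon\,\mathbf H(\mu)-C_\epsilon .$$
Also, $\mathbf M$ is bounded below and $\mathbf M\ge\frac12\mathbf H-C\widehat{\mathbf J}-C$. Combining these gives constants $\kappa',C$, independent of $\chi$, with
$$\mathbf J_\chi(\mu^\circ)-\mathbf J_\chi(\mu)+\mathbf M(\mu)\ge\kappa'\,\mathbf H(\mu)-C. \tag{6.4}$$

*Step 3: a gap.* We claim that for large $R$ there is $\kappa_0>0$ with $\mathbf M\ge\mathbf M(\mu^\circ)+\kappa_0$ on $\mathcal V_c\cap\{\mathbf H_G=R\}$.

Otherwise there are $\mu_j$ in this set with $\mathbf M(\mu_j)\to\mathbf M(\mu^\circ)$. After translating by $G$, we may assume $\mathbf H(\mu_j)\le R+1$. Sets of bounded entropy are precompact in energy [BBEGZ]. So, along a subsequence, there is a fixed $\chi=\hat\omega_{\mu_k}$ with $\mathbf I_\chi(\mu_j)\le1$ for all $j$.

Translate $\chi$ and all $\mu_j$ by one element of $G$, so that $\mu^\circ$ minimizes $\mathbf J_\chi$ on $\mathcal O$. Then (6.3) and (6.4) bound $\limsup\mathbf H(\mu_j)$ independently of $R$. This contradicts $\mathbf H_G(\mu_j)=R$ for large $R$. We fix such an $R>\mathbf H(\mu^\circ)$.

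*Step 4.* Let $\mu\le\Lambda/2$, and take $\chi=\hat\omega_\mu$. The function $\mathbf H_G(\mu_s)$ is continuous in $s$ and starts below $R$. Suppose it equals $R$ at some $s$. Translate $\mu,\chi,\mu_s$ together so that $\mathbf H(\mu_s)\le R+1$. Minimality and (6.1) give $\mathbf M(\mu_s)\le\mathbf M(\mu^\circ)+sC_R$. By Step 3, $s\ge\kappa_0/C_R$.

So there is $s_0>0$, independent of $\mu$, such that $\mathbf H(\mu_{s_0})\le R+1$ after a translation. Minimality of $\mu_{s_0}$ now gives $\mathbf M(\mu)+s_0\mathbf J_\chi(\mu)\ge-C$. With (6.4),
$$(1+s_0^{-1})\,\mathbf M(\mu)\ge\kappa'\,\mathbf H(\mu)-C .$$
The barrier term in $\mathbf M(\mu)$ is at most $\log2$. By Theorem 4.2, $\widehat{\mathbf M}(\mu)\ge\kappa''\mathbf H(\mu)-C\ge\delta\,\widehat{\mathbf J}_G(\mu)-C$. ∎

## 7. Poisson stability

This section concerns Kähler potentials and their weak geodesics. We write $\omega_\varphi=\omega_0+dd^c\varphi$. The K-energy is convex along weak geodesics and lower semicontinuous for the distance $d_1$ [BB, BDL1].

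We use the following non-Archimedean results for rational $\alpha$. Slopes are understood up to positive normalizing constants.

- **(N1)** [BJ1, BJ2] The Monge–Ampère operator is a bijection from finite energy potentials modulo constants to finite energy measures. Divisorial measures have bounded potentials. If $\psi$ is plurisubharmonic and $\psi\le\varphi$ almost everywhere for $\mathrm{MA}(\varphi)$, then $\psi\le\varphi$. The functionals $\|m\|_\alpha$ and $\beta(m)-\int A\,dm$ extend continuously to finite energy measures, in the strong topology.
- **(N2)** [BBJ] Each finite energy potential $\varphi^{\rm na}$ is the limit of a *maximal* geodesic ray from $0$. This ray dominates every plurisubharmonic ray with initial value at most $0$ and limit at most $\varphi^{\rm na}$.
- **(N3)** [Li] A geodesic ray on which $\widehat{\mathbf M}$ is bounded above is maximal. Along a maximal ray with measure $m$, the slope of $\widehat{\mathbf J}$ is $\|m\|_\alpha$ and the slope of $\widehat{\mathbf M}$ is at least $\beta(m)$. Moreover $s^{-1}\int g_s\,\omega_{\varphi_s}^2\to\int g\,dm$ for each model function $g$ with Archimedean lift $g_s$.
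- **(N4)** [BJ3] The slope of $\widehat{\mathbf M}$ along a maximal ray equals $\beta(m)$.

Only the necessity of stability in Theorem 1.2 uses (N4).

### 7.1. Density bounds along geodesics

Density bounds along geodesics were studied in [DL]. Our proof uses Aubin–Yau deformations, as in [DZ].

**Lemma 7.1.** *(i) Let $\varphi_s$, $0\le s\le1$, be the weak geodesic between Kähler potentials with $\omega_{\varphi_i}^2\le K_i\Lambda$. Then $\omega_{\varphi_s}^2\le K_0^{1-s}K_1^s\,\Lambda$.*

*(ii) The maximal ray of an admissible divisorial measure satisfies $\omega_{\varphi_s}^2\le\Lambda$.*

*Proof.* For large $k$ solve
$$(\omega_0-\rho_0/k+dd^cu_s')^2=e^{k(u_s'-\varphi_s)}\mu_0 .$$
These are twisted Kähler–Einstein equations with twisting $k\,\omega_{\varphi_s}$. Păun's theorem [Pa] says that the solutions vary plurisubharmonically when the twisting is smooth and semipositive on the total space. Approximating the geodesic from above, we see that $u'_s$ is a subgeodesic for $\omega_0-\rho_0/k$.

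So $u_s=u_s'+k^{-1}\log q_0$ is an $\omega_0$-subgeodesic. Off $D$ it satisfies
$$\omega_{u_s}^2=e^{k(u_s-\varphi_s)}\Lambda .$$
If $\varphi_s$ is smooth and $\omega_{\varphi_s}^2\le K\Lambda$, the maximum principle gives $k(u_s-\varphi_s)\le\log K$.

In case (i), the geodesic is the envelope of subgeodesics. Therefore $k(u_s-\varphi_s)\le(1-s)\log K_0+s\log K_1$.

In case (ii), let $v=c\,\mathrm{ord}_E$ be in the support of the measure. Take coordinates $(x,x')$ at a general point of $E=\{x=0\}$. Let $\lambda_s$ be normalized Lebesgue measure on $\{e^{-cs}\le|x|\le2e^{-cs},\ |x'|\le1\}$. Admissibility gives $\Lambda\ge c'\lambda_s$ with $c'$ independent of $s$. The mass of $\omega_{u_s}^2$ is bounded, so Jensen's inequality gives $\int(u_s-\varphi_s)\lambda_s\le C$.

The slopes of these averages are the values of the non-Archimedean limits at $v$. So $u^{\rm na}(v)\le\varphi^{\rm na}(v)$. By (N1), $u^{\rm na}\le\varphi^{\rm na}$ everywhere, and by (N2), $u_s\le\varphi_s$.

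In both cases $\omega_{u_s}^2$ obeys the required bound off $D$. For $\epsilon>0$ and large $k$, the function $(1-\epsilon)\varphi_s+\epsilon\inf\varphi_s-\epsilon$ is a subsolution of the equation for $u_s'$. Hence $u_s\to\varphi_s$ locally uniformly off $D$ as $k\to\infty$. The bound passes to the limit, and $\omega_{\varphi_s}^2$ does not charge $D$. ∎

*Proof of Theorem 1.1.* Replacing $\pi_J$ by $t\pi_J$ divides $\Lambda$ by $|t|^2$, and condition (c) is $(\mathrm C_K)$ for a certain $K$. By Propositions 6.3 and 6.4, it suffices to show that $(\mathrm C_{1/2})$ implies $(\mathrm C_K)$ for every $K>1/2$.

Normalize potentials to have zero Monge–Ampère energy. Then $G$ acts by $d_1$-isometries, and $d_1(0,\cdot)$ is comparable to $\widehat{\mathbf J}$ up to additive constants [DR]. Let $d_G$ be the distance from $0$ to the orbit.

Let $\omega_\varphi^2\le K\Lambda$, and translate so that $d_1(0,\varphi)\le d_G(\varphi)+1$. Choose $\theta\in(0,1)$ with $8^{\theta-1}K^\theta\le\frac14$, and let $\varphi_\theta$ be the corresponding point on the geodesic from $0$ to $\varphi$. By Lemma 7.1, $\omega_{\varphi_\theta}^2\le\Lambda/4$. The triangle inequality gives $d_G(\varphi_\theta)\ge\theta\,d_G(\varphi)-1$.

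By truncation and mollification, $\omega_{\varphi_\theta}^2$ is a limit of smooth volume forms at most $\Lambda/2$, with convergence of entropy and hence of energy. So $(\mathrm C_{1/2})$ applies to $\varphi_\theta$. Convexity gives
$$\theta\,\widehat{\mathbf M}(\varphi)\ge\widehat{\mathbf M}(\varphi_\theta)\ge\delta\,d_G(\varphi)-C .\qquad∎$$

### 7.2. The algebraic criterion

*Proof of Theorem 1.2.* Suppose that $G$ is trivial and a cscGK structure exists. Then $(\mathrm C_2)$ holds. Let $m$ be an admissible divisorial measure. By Lemma 7.1(ii) and the approximation just used, $\widehat{\mathbf M}\ge\delta\widehat{\mathbf J}-C$ along its maximal ray. Taking slopes and using (N3) and (N4) gives $\beta(m)\ge\delta'\|m\|_\alpha$.

Conversely, assume uniform Poisson stability. We claim that
$$\widehat{\mathbf M}\ge\delta\,\widehat{\mathbf J}-C\quad\text{on }\{\mu\le\Lambda\}. \tag{7.1}$$
If not, there are normalized potentials $\varphi_j$ in this set with $d_1(0,\varphi_j)\to\infty$ and $\widehat{\mathbf M}(\varphi_j)\le j^{-1}d_1(0,\varphi_j)$. By convexity and entropy compactness, the geodesics from $0$ to $\varphi_j$ subconverge to a unit speed ray $\varphi_s$ with $\widehat{\mathbf M}(\varphi_s)\le0$, as in [BBJ]. By Lemma 7.1(i), $\omega_{\varphi_s}^2\le\Lambda$. By (N3) the ray is maximal, and its measure satisfies $\beta(m)\le0<\|m\|_\alpha$.

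We show that $m$ is admissible. Take a log resolution $Y$ with a normal crossing divisor $\sum E_i$ containing the exceptional locus and the preimage of $D$. Put $x_i=-\log|s_{E_i}|^2$ and $a_i=A(E_i)-\mathrm{ord}_{E_i}D$. Then $\Lambda$ is comparable to $e^{-\sum a_ix_i}$ times a volume form with logarithmic poles along $\sum E_i$.

For rational $\epsilon,R>0$ put
$$g(x)=\min\Big\{\Big(\sum a_ix_i-\epsilon\Big)_+,\ \Big(R-\sum x_i\Big)_+\Big\}.$$
Evaluated at $x_i=v(E_i)$, this is a model function. Up to a bounded error its lift is $s\,g(x/s)$, whose support has $\Lambda$-measure $O(s^2e^{-\epsilon s})$. By (N3), $\int g\,dm=0$.

Hence $\sum A(E_i)v(E_i)\le v(D)$ on a set of full measure. The left side increases to $A(v)$ as the resolution varies. Since $m$ is a Radon measure, it is admissible.

Let $p_Y$ be the retraction onto the cone complex of valuations monomial along $\sum E_i$. It preserves $v(D)$ and does not increase $A$. So the measures $(p_Y)_*m$ are admissible, have entropy at most that of $m$, and converge strongly to $m$ [BJ2]. On the cone complex, $A$ and $v(D)$ are rational and piecewise linear, and plurisubharmonic functions are uniformly Lipschitz. Thus each $(p_Y)_*m$ is a strong limit of admissible divisorial measures, with convergence of entropy.

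Stability and (N1) now give $\beta(m)\ge\delta\|m\|_\alpha>0$. This contradiction proves (7.1).

By (7.1), the character of $G$ defined by $\widehat{\mathbf M}$ is bounded below, so it vanishes. Then $\widehat{\mathbf J}$ is bounded on the orbit of $\mu_0$. Since $G$ acts properly on the space of Kähler metrics, it is compact. A compact connected linear algebraic group is trivial. Theorem 1.1 now gives the cscGK structures. ∎

### 7.3. Examples

*Proof of Corollary 1.3.* (a) If $D$ is smooth and connected, the admissible divisorial valuations are the multiples $c\,\mathrm{ord}_D$. Put $V(x)=\mathrm{vol}(\alpha-xD)$.

For an admissible $m$, the formula for $\|m\|_\alpha$ is the Kantorovich dual of a transport problem. The cost is $cx$, and the marginals are $m$ and $-dV/V(0)$. The optimal coupling reverses the order. With $r(c)=m\{c_i>c\}$, this gives
$$\int A\,dm=\int_0^\infty r(c)\,dc,\qquad\|m\|_\alpha=\int_0^\infty n_{r(c)}\,dc,$$
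where
$$n_r=\max_{a\ge0}\Big\{\int_0^a\frac{V(x)}{V(0)}\,dx-(1-r)a\Big\}.$$
The maximum occurs where $V(a)=(1-r)V(0)$. Since $K_M=-D$, the derivative of $n_r$ along $\alpha+sK_M$ is
$$-r+\frac{2\,\alpha\cdot D}{\alpha^2}\int_0^a\frac{V(x)}{V(0)}\,dx\ \ge\ -r+\frac{2\,\alpha\cdot D}{\alpha^2}\,n_r .$$
Therefore $\beta(m)\ge\frac{2\alpha\cdot D}{\alpha^2}\|m\|_\alpha$, and Theorem 1.2 applies.

(b) Under the first hypothesis the K-energy is coercive on all of $\alpha$ [BDL2], so Theorem 1.1(c) holds. The second statement is the implication from (a) to (b) in Theorem 1.1.

(c) By homogeneity, $\beta(m)=\int A\,dm-\|m\|_\alpha$. The energy is convex in $m$ and equals $S(v)$ at $\delta_v$. So uniform Poisson stability is equivalent to $A\ge(1+\delta)S$ on admissible divisors for some $\delta>0$. ∎

## References

[AFSU] V. Apostolov, X. Fu, J. Streets, Y. Ustinovskiy, *The generalized Kähler Calabi–Yau problem*, Amer. J. Math. (2026).

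[APS] V. Apostolov, B. Pym, J. Streets, *Poisson K-stability and the semiclassical Yau–Tian–Donaldson correspondence*, arXiv:2607.06688.

[ASU] V. Apostolov, J. Streets, Y. Ustinovskiy, *The Riemannian and symplectic geometry of the space of generalized Kähler structures*, arXiv:2302.07314.

[BB] R. Berman, B. Berndtsson, *Convexity of the K-energy on the space of Kähler metrics and uniqueness of extremal metrics*, J. Amer. Math. Soc. 30 (2017).

[BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. Reine Angew. Math. 751 (2019).

[BBJ] R. Berman, S. Boucksom, M. Jonsson, *A variational approach to the Yau–Tian–Donaldson conjecture*, J. Amer. Math. Soc. 34 (2021).

[BDL1] R. Berman, T. Darvas, C. H. Lu, *Convexity of the extended K-energy and the large time behavior of the weak Calabi flow*, Geom. Topol. 21 (2017).

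[BDL2] R. Berman, T. Darvas, C. H. Lu, *Regularity of weak minimizers of the K-energy and applications to properness and K-stability*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[BJ1] S. Boucksom, M. Jonsson, *Global pluripotential theory over a trivially valued field*, Ann. Fac. Sci. Toulouse 31 (2022).

[BJ2] S. Boucksom, M. Jonsson, *A non-Archimedean approach to K-stability, II: divisorial stability and openness*, J. Reine Angew. Math. 805 (2023).

[BJ3] S. Boucksom, M. Jonsson, *On the Yau–Tian–Donaldson conjecture*, preprint (2025); see also the survey arXiv:2602.10800.

[BK] Z. Błocki, S. Kołodziej, *On regularization of plurisubharmonic functions on manifolds*, Proc. Amer. Math. Soc. 135 (2007).

[BM] S. Bando, T. Mabuchi, *Uniqueness of Einstein Kähler metrics modulo connected group actions*, Adv. Stud. Pure Math. 10 (1987).

[Bo] L. Boulanger, *Toric generalized Kähler structures*, J. Symplectic Geom. 17 (2019).

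[Bu] N. Buchdahl, *On compact Kähler surfaces*, Ann. Inst. Fourier 49 (1999); *A Nakai–Moishezon criterion for non-Kähler surfaces*, ibid. 50 (2000).

[CC] X. Chen, J. Cheng, *On the constant scalar curvature Kähler metrics I, II*, J. Amer. Math. Soc. 34 (2021).

[DGL] E. Di Nezza, V. Guedj, C. H. Lu, *Finite entropy vs finite energy*, Comment. Math. Helv. 96 (2021).

[DL] E. Di Nezza, C. H. Lu, *Geodesic distance and Monge–Ampère measures on contact sets*, Anal. Math. 48 (2022).

[DR] T. Darvas, Y. Rubinstein, *Tian's properness conjectures and Finsler geometry of the space of Kähler metrics*, J. Amer. Math. Soc. 30 (2017).

[DZ] T. Darvas, K. Zhang, *A YTD correspondence for constant scalar curvature metrics*, preprint (2025); *Understanding entropy using Aubin–Yau deformations*, arXiv:2610.21198.

[GL] V. Guedj, C. H. Lu, *Quasi-plurisubharmonic envelopes 3: solving Monge–Ampère equations on Hermitian manifolds*, J. Reine Angew. Math. 800 (2023).

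[Go1] R. Goto, *Scalar curvature as moment map in generalized Kähler geometry*, J. Symplectic Geom. 18 (2020).

[Go2] R. Goto, *Matsushima–Lichnerowicz type theorems of Lie algebra of automorphisms of generalized Kähler manifolds of symplectic type*, Math. Ann. 384 (2022).

[HS] H. Huang, L. Sheng, *Splitting and mixed deformations of toric generalized Kähler potentials*, arXiv:2611.19590.

[Ko] S. Kołodziej, *The complex Monge–Ampère equation*, Acta Math. 180 (1998).

[Li] C. Li, *Geodesic rays and stability in the cscK problem*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[Pa] M. Păun, *Relative adjoint transcendental classes and Albanese map of compact Kähler manifolds with nef Ricci curvature*, Adv. Stud. Pure Math. 74 (2017).

[TW] V. Tosatti, B. Weinkove, *The complex Monge–Ampère equation on compact Hermitian manifolds*, J. Amer. Math. Soc. 23 (2010).

[TWWY] V. Tosatti, Y. Wang, B. Weinkove, X. Yang, *$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry*, Calc. Var. Partial Differential Equations 54 (2015).
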